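\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Diag}{Diag}
\DeclareMathOperator{\poly}{poly}

\begin{document}
\title{{\sf Polynomial-Time Solvability of Convex Polynomial Programs and Semidefinite Programs without Compactness}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The standard polynomial-time guarantees for convex optimization require a ball that contains a solution and whose radius has polynomially many bits. Convex polynomial programs and semidefinite programs (SDPs), including Lasserre's relaxations, need not have such a ball. We remove this requirement in the Turing model by using floating-point output and relative error.

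We first solve convex polynomial programs of fixed degree, with any number of nonlinear constraints, to accuracy $\eps$ in time polynomial in the input length and $\log(1/\eps)$. We then give an algorithm with the same kind of running time for \textit{arbitrary} SDPs. It either correctly reports infeasibility or solves an instance whose entries each differ from the given ones by a relative error at most $\eps$. No bound on the solutions and no Slater condition are assumed. This algorithm uses the recent polynomial-time solver for $\ell_\infty$ contractions. As consequences, \textit{exact} sum-of-squares certificates of any magnitude can be found in polynomial time whenever their Gram matrices are well conditioned after diagonal scaling, and \textit{exact} SDP feasibility can be decided in polynomial time for almost every choice of the trailing bits of the data.

\bigskip
{\bf AMS subject class:} 90C22, 90C25, 90C60, 68Q25
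\end{abstract}

\section{Introduction}

\noindent Jeyakumar, Ph\d{a}m and Li \cite{JPL} proved that the Lasserre hierarchy \cite{Las}, with one additional generator, converges for every convex polynomial program that has a minimizer, whether or not the feasible set is compact. The reason to want such a theorem is computational, since each relaxation is an SDP. At this point, however, compactness returns. The polynomial bounds for the ellipsoid method and for interior-point methods \cite{GLS,dKV} depend on $\log R$, where $R$ bounds the norm of a solution. For Khachiyan's system
\begin{equation}\label{khach}
x_1\ge 2,\qquad x_{i+1}\ge x_i^2\quad(1\le i<n),
\end{equation}
which is both a convex polynomial system and an SDP, $\log R$ is exponential in $n$.
\medskip

\noindent Known positive results cover special classes. Slot, Steurer and Wiedmer \cite{SSW} bound $R$ for a convex polynomial objective over a polyhedron. Porkolab and Khachiyan \cite{PK} treat SDPs of fixed dimension, and \cite{RW,GPS,GMV} treat classes of sum-of-squares programs. In the other direction, O'Donnell \cite{OD} showed that sum-of-squares certificates of degree two can require doubly exponential coefficients. Pataki and Touzov \cite{PT} found the pattern (\ref{khach}) in a broad class of strictly feasible SDPs and asked whether such solutions can be represented in polynomial space.
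\medskip

\noindent This paper gives polynomial-time algorithms that need no bound on $R$. The \textit{exponents} of a solution always have polynomially many bits. We find them by solving a fixed-point problem in logarithmic coordinates, after which the ellipsoid method finds the leading digits.
\medskip

\noindent{\bf \textit{Main Contributions}}\\
For convex polynomials $f,g_1,\ldots,g_m$ of fixed degree with finite optimal value $f^*$, we compute in polynomial time a point with
$$g_j(x)\le\eps\quad(1\le j\le m),\qquad f(x)\le f^*+\eps(1+|f^*|)$$
(Theorem \ref{convex}).
\medskip

\noindent Our main result concerns an arbitrary linear matrix inequality $A_0+\sum_kx_kA_k\succeq0$. In time polynomial in the input length and $\log(1/\eps)$, we either correctly report infeasibility or compute an exact solution for data $\tilde A_k$ with
$$|\tilde A_k-A_k|\le\eps|A_k|\quad\mbox{entrywise}$$
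(Theorem \ref{sdp}). Zero entries stay zero. Additional rational linear equations may be imposed, and they are satisfied exactly.
\medskip

\noindent Two exact results follow. If a rational affine space contains a matrix $X\succeq0$ with $\kappa X\succeq\Diag X$, we find a positive semidefinite matrix in that space in time polynomial in the input length and $\log\kappa$ (Corollary \ref{exact}). This applies to all Lasserre relaxations (Corollary \ref{sos}). Also, for any prescribed zeros, signs, exponents and leading bits of the data, we decide exact feasibility for all but an exponentially small fraction of the choices of polynomially many trailing bits (Theorem \ref{generic}).
\medskip

\noindent{\bf \textit{Significance and Relation to Earlier Methods}}\\
Entrywise relative error is the error made by storing data in floating point. Thus SDP is solvable in polynomial time in the backward-error sense of numerical analysis, with no regularity assumption. For this notion of accuracy, the size of the solutions is no obstacle.
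\medskip

\noindent Theorem \ref{convex} uses only classical tools. Theorem \ref{sdp} is proved by a polynomial-time reduction to finding a fixed point of an $\ell_\infty$ contraction. That problem was recently solved in polynomial time by Fearnley \cite{Fea}, using the search procedure of OpenAI's strongly polynomial algorithm for linear programming \cite{OAI}. The idea of searching for a hidden vector of scales is taken from that line of work and from rescaling methods such as \cite{Chu}. The closest earlier result for SDP is due to Allamigeon, Gaubert and Skomra \cite{AGS}, who reduce nonarchimedean SDPs with generic valuations to stochastic games. We assume no genericity, and our fixed-point map is defined by bounded SDPs, so it takes account of digits as well as exponents.
\medskip

\noindent We do not settle the worst-case complexity of exact SDP feasibility, which is at least as hard as comparing numbers given by arithmetic circuits \cite{TV}.

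\section{Convex Polynomial Programs without Compactness}

Throughout, $\|\cdot\|$ is the maximum norm, logarithms have base $2$, and running times count bit operations. The input length is denoted by $L$. The symbols $\Gamma,\Gamma_0,\Gamma_1,\ldots$ denote positive integers computable in polynomial time.

A {\em float} is a number $q2^e$, where the rational $q$ and the integer $e$ are written in binary. A {\em float sum} is a finite sum of floats, stored as a list. For instance, $2^{2^n}+1$ is a float sum of length $O(n)$. We use the following operations.

\begin{lemma}[{\bf Computing with Floats}]\label{floats}
The following can be computed in polynomial time.
\begin{enumerate}
\item[{\rm (i)}] The sign of a float sum, and a float approximating it with relative error $2^{-p}$, where $p$ is given in unary.
\item[{\rm (ii)}] The maximum, as a float sum, of a rational linear form on a polytope $\{x: c_i(x)\le 2^{e_i},\ 1\le i\le M\}$, where the $c_i$ are rational linear forms and the $e_i$ are binary integers.
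\item[{\rm (iii)}] Given a rational subspace $V$, rational linear forms $a_i$ with no common zero in $V\setminus\{0\}$, and positive floats $w_i$: an integer $\Gamma$ and an isomorphism $\Phi\colon\R^r\to V$ with
$$\|\xi\|\le\max_i\frac{|a_i(\Phi\xi)|}{w_i}\le\Gamma\|\xi\|\qquad(\xi\in\R^r).$$
Here $\Phi\xi=\sum_l\xi_l\omega_lb_l$ with floats $\omega_l$ and rational vectors $b_l\in V$.
\end{enumerate}
\end{lemma}
\begin{proof} See the Appendix. \end{proof}

The next statement combines the standard bounds for quantifier elimination and for sample points of semi-algebraic sets.

\begin{lemma}[{\bf Doubly Exponential Bounds} {\cite[Chapters 13 and 14]{BPR}}]\label{range}
Let a nonempty set be defined by a formula with at most one block of quantifiers, $\nu$ variables in all, and $s$ integer polynomials of degree at most $d\ge2$ and coefficient bit length at most $\tau$. Then it contains a point $x$ with $\log(1+\|x\|)\le\tau(sd)^{O(\nu^2)}$.
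\end{lemma}

For float data, clearing denominators gives $\tau\le2^{O(L)}$. Nonzero quantities can be bounded from below by adjoining their reciprocals as variables. Consequently, for each problem in this paper we can compute an integer $T=2^{\poly(L)}$ such that a feasible instance has a solution whose nonzero coordinates have absolute values in $[2^{-T},2^T]$. The same bounds hold for an attained nonzero optimal value $v$.

We will twice use the following {\em bisection}. Suppose that a test, applied to a float $\tau$, succeeds whenever $\tau\ge v$. Bisect the ordered set consisting of $0$ and the floats with $p$ significant bits and absolute value in $[2^{-T},2^{T+1}]$. The upper endpoint always passes the test, and the lower endpoint is always less than $v$. After $O(p+\log T)$ tests the endpoints are consecutive, so we have found a successful
\begin{equation}\label{bisect}
\tau\le v+2^{1-p}|v|.
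\end{equation}

Now fix $d\ge2$ and consider
\begin{equation}\label{CP}
f^*:=\inf\{f(x)\mid x\in\R^n,\ g_j(x)\le0,\ j=1,\ldots,m\},
\end{equation}
where $f,g_1,\ldots,g_m$ are convex polynomials of degree at most $d$ with rational coefficients. Convexity is promised and is not tested. If $f^*$ is finite, it is attained \cite{BK}.

The following lemma describes the growth of a convex polynomial in every direction. It is a two-sided form of the coercivity results in \cite[Lemma 2.2]{JPL} and \cite{SSW}.

\begin{lemma}[{\bf Growth of Convex Polynomials}]\label{growth}
Let $D\ge0$ be a convex polynomial of degree at most $d$ with rational coefficients and $D(0)=0$. There is an integer $C_d\ge1$, depending only on $d$, such that
\begin{equation}\label{shrink}
D(\theta x)\le C_d\,\theta^2D(x)\qquad(x\in\R^n,\ |\theta|\le2).
\end{equation}
Moreover, one can compute in polynomial time rational linear forms $a_i$, integers $2\le k_i\le d$ and an integer $\Gamma$ such that $N(x):=\max\{1,\max_i|a_i(x)|^{k_i}\}$ satisfies
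\begin{equation}\label{sandwich}
\Gamma^{-1}N(x)\le1+D(x)\le\Gamma N(x)\qquad(x\in\R^n).
\end{equation}
\end{lemma}
\begin{proof} See the Appendix. \end{proof}

\begin{theorem}[{\bf Polynomial-Time Convex Polynomial Programming}]\label{convex}
For Problem {\rm(\ref{CP})} and rational $\eps\in(0,1)$, the following tasks can be carried out in time polynomial in $L$ and $\log(1/\eps)$. The coordinates of the output are float sums.
\begin{enumerate}
\item[{\rm (i)}] Given a float $\tau$, either report correctly that no feasible point has $f(x)\le\tau$, or find $x$ with $g_j(x)\le\eps$ for all $j$ and $f(x)\le\tau+\eps(1+|\tau|)$.
\item[{\rm (ii)}] If $f^*$ is finite, find $x$ with $g_j(x)\le\eps$ for all $j$ and $f(x)\le f^*+\eps(1+|f^*|)$.
\end{enumerate}
\end{theorem}

\begin{proof}
We first prove (i). By Lemma \ref{range}, we can compute a power of two $R\ge1$, written as a float, such that if some feasible point has $f\le\tau$, then there is such a point $x^*$ with $\|x^*\|\le R$.

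Put $g_0:=f$ and write
$$g_j=g_j(0)+\ell_j+D_j\qquad(0\le j\le m),$$
where $\ell_j$ is the linear part. By convexity, $D_j\ge0$. Let $a_{ji},k_{ji}$ be given by Lemma \ref{growth} for $D_j$, with a common constant $\Gamma_0$. Let $r_0$ be a power of two in $[1+|\tau|,2(1+|\tau|)]$, let $r_j:=1$ for $j\ge1$, and set
$$C:=\{x\mid\|x\|\le R,\ \ell_j(x)+D_j(x)\le r_j,\ 0\le j\le m\}.$$
Our first aim is to find coordinates in which $C$ is well rounded.
\medskip

\noindent{\bf [Orders of Magnitude by Contraction]}.
For $t\in[1,\infty)^{m+1}$ define
\begin{align*}
P(t)&:=\{x\mid\|x\|\le R,\ \ell_j(x)\le r_j,\ |a_{ji}(x)|\le t_j^{1/k_{ji}}\mbox{ for all }j,i\},\\
\Psi_j(t)&:=\Gamma_0\Big(2r_j+\max_{x\in P(t)}(-\ell_j(x))\Big).
\end{align*}
Since $0\in P(t)$, we have $\Psi_j(t)\ge1$. If $C\subseteq P(t)$, then (\ref{sandwich}) gives, for $x\in C$,
$$|a_{ji}(x)|^{k_{ji}}\le\Gamma_0(1+D_j(x))\le\Gamma_0(1+r_j-\ell_j(x))\le\Psi_j(t).$$
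Hence $C\subseteq P(\Psi(t))$ as well.

If $t\le\lambda t'$ with $\lambda\ge1$, then $P(t)\subseteq\sqrt\lambda\,P(t')$, because every $k_{ji}\ge2$. So $\Psi(t)\le\sqrt\lambda\,\Psi(t')$. Thus $\Psi$ contracts the metric $\max_j|\log(t_j/t_j')|$ by the factor $1/2$.

Let $\hat P(t)$ be obtained from $P(t)$ by rounding the right-hand sides up to powers of two. Then $P(t)\subseteq\hat P(t)\subseteq2P(t)$. By Lemma \ref{floats}, we can compute a vector $t^+$ of powers of two with $\Psi(t)\le t^+\le4\Psi(t)$.

Start from a vector $t$ so large that the bounds on the $a_{ji}$ follow from $\|x\|\le R$, and iterate $t\mapsto t^+$. The distances $\Delta_l$ between consecutive iterates satisfy $\Delta_{l+1}\le\Delta_l/2+2$ and $\Delta_0\le2^{\poly(L)}$. After polynomially many steps $\Delta_l\le5$. We then have a vector $t$ with
$$C\subseteq P:=\hat P(t),\qquad t\le2^7\,\Psi(t).$$

\noindent{\bf [A Copy of $P$ inside $C$]}.
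Let $s_j\ge0$ be the maximum of $-\ell_j$ on $P$, attained at $y^j$. By (\ref{sandwich}),
$$D_j(x)\le2^d\Gamma_0t_j\le\Gamma_1(r_j+s_j)\qquad(x\in P),$$
where $\Gamma_1:=2^{d+8}\Gamma_0^2$. For $x\in P$, the point $\bar x:=(x+\sum_{j=0}^my^j)/(m+2)$ lies in $P$ and satisfies $\ell_j(\bar x)\le r_j-s_j/(m+2)$. With $\theta:=1/((m+2)C_d\Gamma_1)$, inequality (\ref{shrink}) yields
$$\ell_j(\theta\bar x)+D_j(\theta\bar x)\le\theta r_j-\frac{\theta s_j}{m+2}+\frac{\theta(r_j+s_j)}{m+2}\le r_j.$$
Therefore $C$ contains a translate of $\frac{\theta}{m+2}P$.
\medskip

\noindent{\bf [Rounding]}.
Write $P=\{x\mid c_i(x)\le\beta_i,\ 1\le i\le M\}$ and let $u_i$ be the maximum of $\beta_i-c_i$ on $P$. As $0\in P$, we have $u_i\ge\beta_i>0$ and $|c_i|\le u_i$ on $P$. The average $\hat x$ of $M$ corresponding maximizers has slack at least $u_i/M$ in the $i$th inequality. So $P$ contains $\hat x+h$ whenever $|c_i(h)|\le u_i/M$ for all $i$.

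Compute floats $w_i\in[u_i,2u_i]$ and apply Lemma \ref{floats}(iii) to the forms $c_i$. Then $\Phi^{-1}P$ lies in $[-1,1]^n$ and contains a cube of half-width $1/(2M\Gamma)$. By the previous step,
\begin{equation}\label{round}
\Phi^{-1}C\mbox{ lies in }[-1,1]^n\mbox{ and contains a cube of half-width }1/\Gamma_2.
\end{equation}

\noindent{\bf [Leading Digits by the Ellipsoid Method]}.
Let $B:=1+\max_{0\le j\le m}|g_j(0)|$ and
$$S:=\{x\mid\|x\|\le R,\ f(x)\le\tau+\eps(1+|\tau|),\ g_j(x)\le\eps,\ 1\le j\le m\}.$$
On $S$ we have $g_j-g_j(0)\le3Br_j$ for $0\le j\le m$. By convexity, $S\subseteq3B\,C$.

Suppose that $x^*$ exists and put $\eta:=\eps/(4B)$. For $y\in C$ and $x=(1-\eta)x^*+\eta y$, convexity gives $g_j(x)\le\eta B$ for $j\ge1$ and
$$f(x)\le\tau+\eta(|\tau|+r_0+B)\le\tau+\eps(1+|\tau|).$$
So $S$ contains a translate of $\eta C$. By (\ref{round}), $\Phi^{-1}S$ lies in $[-3B,3B]^n$ and, if $x^*$ exists, contains a cube of half-width $\eta/\Gamma_2$.

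At a rational point $\xi$, the values and partial derivatives of the constraints defining $\Phi^{-1}S$ are float sums of polynomial length. By Lemma \ref{floats}(i), we can test membership exactly and approximate the normalized gradient of a violated constraint to any prescribed precision. If that gradient is zero, then $S$ is empty. The central-cut ellipsoid method \cite[Section 3.2]{GLS} therefore finds in polynomial time a rational $\xi$ with $\Phi\xi\in S$, or shows that $\Phi^{-1}S$ has too little volume for $x^*$ to exist. This proves (i).

For (ii), apply (i) with accuracy $\eps':=2^{1-p}\le\eps/3$ in the bisection (\ref{bisect}). Since $\tau\mapsto\tau+\eps'(1+|\tau|)$ is increasing, the resulting point has $f(x)\le f^*+3\eps'(1+|f^*|)$.
\end{proof}

\begin{remark}[{\bf Comparison with the polyhedral case}]{\rm
For affine $g_j$, the algorithm of \cite{SSW} allows unbounded degree and returns an exactly feasible rational point with additive error in the objective. It rests on a singly exponential bound for a minimizer. Minimizing $x_n$ subject to (\ref{khach}) shows that no such bound holds for (\ref{CP}), even for approximate solutions. Some succinct form of output is therefore necessary in Theorem \ref{convex}.
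}\end{remark}

\section{Semidefinite Programs and Sums of Squares Representations}

In Section 2, the map on orders of magnitude was a $1/2$-contraction, so iterating it was enough. For SDPs the corresponding map is only nonexpansive, and we need the following result. It is due to Fearnley \cite[Theorem 3.9 and Section 4]{Fea}, building on \cite{OAI}. We rely on the account of it in \cite{MPG}.

\begin{lemma}[{\bf Fixed Points of $\ell_\infty$ Contractions}]\label{solver}
Let $G\colon[0,1]^N\to[0,1]^N$ be given by an evaluation oracle and satisfy $\|G(q)-G(q')\|\le(1-\gamma)\|q-q'\|$. A point $q$ with $\|G(q)-q\|\le\eta$ can be found deterministically with $\poly(N,\log(1/\gamma),\log(1/\eta))$ queries, each of bit length bounded in the same way. The running time is polynomial in these parameters and the length of the answers.
\end{lemma}

Our map can only be evaluated approximately, which causes no difficulty.

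\begin{lemma}[{\bf Approximate Evaluation}]\label{inexact}
If the oracle in Lemma {\rm\ref{solver}} returns $G(q)$ with error at most $\eta$, then a point within distance $2\eta/\gamma$ of the fixed point of $G$ can be found with polynomial overhead.
\end{lemma}
\begin{proof} See the Appendix. \end{proof}

Let $A_0,\ldots,A_m$ be symmetric $n\times n$ matrices whose entries are floats. This includes rational data. Let $V$ be a rational subspace of $\R^{m+1}$. Absolute values of matrices, and the relation $\le$ between matrices, are taken entrywise, while $\succeq$ is the semidefinite order. We write $\Diag X$ for the diagonal part of $X$. Put
$$A(y):=\sum_{k=0}^my_kA_k,\qquad |A|(y):=\sum_{k=0}^m|y_k|\,|A_k|,$$
and consider the system
\begin{equation}\label{LMI}
y\in V,\qquad y_0>0,\qquad A(y)\succeq0.
\end{equation}
This is the general semidefinite feasibility problem in homogeneous coordinates, with $x_k=y_k/y_0$. Solutions will be returned in these coordinates.

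\begin{theorem}[{\bf Polynomial-Time Semidefinite Programming}]\label{sdp}
Given {\rm(\ref{LMI})} and a rational $\eps\in(0,1)$, a deterministic algorithm, running in time polynomial in $L$ and $\log(1/\eps)$, does one of the following:
\begin{enumerate}
\item[{\rm (a)}] it reports correctly that {\rm(\ref{LMI})} has no solution;
\item[{\rm (b)}] it returns a vector $y\in V$ of float sums, with $y_0>0$, such that
\begin{equation}\label{backward}
A(y)+E\succeq0\quad\mbox{for some symmetric $E$ with }\ |E|\le\eps\,|A|(y).
\end{equation}
\end{enumerate}
In case {\rm(b)} there are symmetric matrices $\tilde A_k$ with $|\tilde A_k-A_k|\le\eps|A_k|$ and $\sum_ky_k\tilde A_k\succeq0$.
\end{theorem}

\begin{proof}
Append the $1\times1$ block $(y_0)$ to $A(y)$, and let $n$ denote the new matrix size. Since $\eps<1$, condition (\ref{backward}) now forces $y_0\ge0$, so it suffices to obtain $y_0\ne0$. Put
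$$\theta:=16^{-m-2},\qquad\delta:=\frac{\eps\theta}{n+1}.$$
By Lemma \ref{range} and homogeneity, we can compute an integer $T\ge2$, with $T=2^{\poly(L)}$, that has the following property. If (\ref{LMI}) is feasible, it has a solution $y^*$ whose nonzero coordinates satisfy $2^{-T}\le|y_k^*|\le1$. In the feasible case, fix such a $y^*$.
\medskip

\noindent{\bf [A Monotone Family of Relaxations]}.
A positive vector $w$ is a guess for the magnitudes of the variables. Set
$$W:=|A|(w),\qquad U_{ij}:=W_{ij}+\sqrt{W_{ii}W_{jj}},$$
and define
$$\mathcal R(w):=\{y\in V\mid |y|\le w,\ |A(y)-Y|\le\delta U\mbox{ for some }Y\succeq0\}.$$
This set is compact and convex, and it contains $0$. The entries of $U$ are nondecreasing and homogeneous of degree one in $w$. Hence $\mathcal R(w)\subseteq\mathcal R(w')$ for $w\le w'$, and $\mathcal R(\lambda w)=\lambda\mathcal R(w)$ for $\lambda>0$. Define
$$F_k(w):=\max_{y\in\mathcal R(w)}|y_k|,\qquad\varphi_k(q):=\log\max\{F_k(2^q),\,2^{q_k-1}\},$$
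where $2^q$ is taken coordinatewise. With $\mathbf 1$ the all-ones vector, the map $\varphi$ is order preserving and satisfies
$$\varphi(q+t\mathbf 1)=\varphi(q)+t\mathbf 1,\qquad q-\mathbf 1\le\varphi(q)\le q.$$
The first two properties imply $\|\varphi(q)-\varphi(q')\|\le\|q-q'\|$.
\medskip

\noindent{\bf [Evaluation by a Bounded SDP]}.
Let $w$ be a vector of positive floats. We show that a point $y\in\mathcal R(w)$ of float sums, with $|y_k|/w_k$ within $O(\eta)$ of $F_k(w)/w_k$, can be computed in time polynomial in $L$, the length of $w$, $\log(1/\eps)$ and $\log(1/\eta)$.

Apply Lemma \ref{floats}(iii) to the coordinate forms on $V$ with weights $w$. Substitute $y=\Phi\xi$ and $Y_{ij}=\sqrt{W_{ii}W_{jj}}\,Z_{ij}$. Every matrix $Y$ occurring in the definition of $\mathcal R(w)$ has $Y_{ii}\le(1+2\delta)W_{ii}\le2W_{ii}$. In particular, its $i$th row vanishes if $W_{ii}=0$. So $\mathcal R(w)$ is the image under $(\xi,Z)\mapsto\Phi\xi$ of the set $\mathcal K$ given by
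$$\|\xi\|\le1,\qquad Z\succeq0,\qquad Z_{ii}\le2,\qquad|h(\xi,Z)|\le1,$$
where $h$ runs over the linear forms
$$\frac{(\Phi\xi)_l}{w_l}\qquad\mbox{and}\qquad\frac{A(\Phi\xi)_{ij}-\sqrt{W_{ii}W_{jj}}\,Z_{ij}}{\delta U_{ij}}\quad(U_{ij}>0).$$
When $U_{ij}=0$, the numerator vanishes identically and no constraint is needed.

We have $|A(\Phi\xi)_{ij}|\le\Gamma\|\xi\|W_{ij}$. Thus each form $h$ is bounded by $\Gamma/\delta$ on the unit cube, however large or small the $w_l$ are. It follows that $\mathcal K$ lies in the cube of half-width $2$ and contains the Euclidean ball of radius $\rho:=\delta/(2\Gamma)$ about $(0,\rho I)$.

The coefficients of the forms $h$ can be computed to any prescribed absolute precision by Lemma \ref{floats}(i). For $\eta\le1/4$, replace each $h$ by a rational form that differs from it by at most $\eta$ on the cube of half-width $2$, and replace its bound $1$ by $1-\eta$. The resulting set $\mathcal K'$ has rational data of polynomial length, and
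$$(1-2\eta)\mathcal K\subseteq\mathcal K'\subseteq\mathcal K.$$
It has known inner and outer balls of polynomial bit length. So a rational point of $\mathcal K'$ that maximizes a given rational linear form to within $\eta$ can be found in polynomial time \cite{GLS,dKV}. Applying this to the rounded forms $\pm(\Phi\xi)_k/w_k$ proves the claim.

Since $\varphi$ is nonexpansive and $2^q$ can be approximated by floats, we can now evaluate $\varphi(q)$ to any prescribed precision in polynomial time.
\medskip

\noindent{\bf [Orders of Magnitude from a Fixed Point]}.
Let $\gamma:=1/(12T)$ and define
$$G_k(q):=\max\{(1-\gamma)\varphi_k(q),\,-2T\}.$$
Then $G$ is an order-preserving $(1-\gamma)$-contraction of the cube $[-2T,0]^{m+1}$ into itself. Let $q^*$ be its fixed point. As $\log T$ is polynomial in $L$, rescaling the cube and applying Lemma \ref{inexact} gives in polynomial time a vector $q$ with $\|q-q^*\|\le1/8$.

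Suppose that $y^*$ exists. Put $z_k:=\log|y_k^*|$ if $y_k^*\ne0$, and $z_k:=-2T$ otherwise. Then $y^*\in\mathcal R(2^z)$, so $\varphi_k(z)=z_k\le0$ whenever $y^*_k\ne0$. Hence $G(z)\ge z$. The iterates of $z$ under $G$ increase to $q^*$, and therefore
\begin{equation}\label{dominate}
y_k^*\ne0\quad\Longrightarrow\quad q_k^*\ge z_k\ge-T.
\end{equation}

If $q_0<-T-1$, we report infeasibility, which is correct by (\ref{dominate}). If $q_k<-T-1$ for some $k\ne0$, we impose $y_k=0$, delete this variable and start again with the same $T$ and $\delta$. By (\ref{dominate}), this preserves $y^*$. There are at most $m$ restarts.

It remains to treat the case in which $q_k\ge-T-1$ for all surviving variables, among them $y_0$. From now on we do not assume feasibility. We have $q_k^*>-2T$, so $q_k^*=(1-\gamma)\varphi_k(q^*)$ and
$$\varphi_k(q^*)=q_k^*+\gamma\varphi_k(q^*)\ge q_k^*-\gamma(2T+1)\ge q_k^*-\tfrac14.$$
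Choose floats $w_k$ with $|\log w_k-q_k|\le1/8$. Nonexpansiveness gives $\varphi_k(\log w)\ge\log w_k-3/4$, that is, $F_k(w)\ge2^{-3/4}w_k$. By the evaluation step, we can compute for every surviving $k$ a point
$$y^{(k)}\in\mathcal R(w)\quad\mbox{with}\quad|y^{(k)}_k|\ge w_k/2.$$

\noindent{\bf [Combination without Cancellation]}.
Number the surviving variables $1,\ldots,N$, where $N\le m+1$. Choose $c_k\in\{0,16^{-k}\}$ successively so that
$$\Big|\sum_{l\le k}c_l\,y_k^{(l)}\Big|\ge\tfrac14\,16^{-k}w_k.$$
One of the two choices works, because the two resulting sums differ by at least $\frac12\,16^{-k}w_k$. Lemma \ref{floats}(i) tells us which.

Put $y:=\sum_lc_ly^{(l)}$. Since $\sum_lc_l\le1$, we have $y\in\mathcal R(w)$. The terms with $l>k$ change the $k$th coordinate by at most $\frac1{15}16^{-k}w_k$. Hence
$$|y_k|\ge\tfrac16\,16^{-k}w_k\ge\theta w_k\qquad(1\le k\le N).$$
So every surviving variable is nonzero, and $W\le\theta^{-1}|A|(y)$.
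\medskip

\noindent{\bf [Backward Error]}.
Take $Y\succeq0$ with $|Y-A(y)|\le\delta U$. Split $Y-A(y)=E'+E''$ into symmetric matrices with $|E'|\le\delta W$ and $|E''_{ij}|\le\delta\sqrt{W_{ii}W_{jj}}$. The Cauchy--Schwarz inequality gives $E''\preceq n\delta\Diag W$. Thus $E:=E'+n\delta\Diag W$ satisfies
$$A(y)+E\succeq Y\succeq0,\qquad|E|\le(n+1)\delta W\le\eps\,|A|(y).$$
This is (\ref{backward}). Finally, as in the theorem of Oettli and Prager \cite{OP}, set
$$(\tilde A_k)_{ij}:=(A_k)_{ij}+\operatorname{sign}(y_k)\,|(A_k)_{ij}|\,\frac{E_{ij}}{|A|(y)_{ij}},$$
with $0/0:=0$. Then $|\tilde A_k-A_k|\le\eps|A_k|$ and $\sum_ky_k\tilde A_k=A(y)+E$.
\end{proof}

\begin{example}[{\bf Why a game-solving algorithm is needed}]{\rm
Consider finitely many constraints
$$z_i\le\max_{j\in J}(z_j+b_j),\qquad i\notin J,\quad b_j\in\mathbb Z,$$
in $N$ variables with values in $\R\cup\{-\infty\}$. Deciding whether there is a solution with $z_0$ finite is equivalent to solving a mean-payoff game \cite{AGG}. Let $K>N\log(2N)$ be an integer, and form the diagonal system
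$$y\ge0,\qquad y_0>0,\qquad y_i\le\sum_{j\in J}2^{Kb_j}y_j.$$
A solution $z$ gives the solution $y=2^{Kz}$. Conversely, let $y$ satisfy (\ref{backward}) with $\eps=1/3$ and $y_0>0$. Then $y\ge0$, and $z=K^{-1}\log y$ satisfies each constraint up to the error $\eta=K^{-1}\log(2N)<1/N$. Choose $s$ so that every finite $z_j+s$ has fractional part less than $1-\eta$. Then $\lfloor z+s\mathbf 1\rfloor$ is an exact solution.

So any proof of Theorem \ref{sdp} yields a polynomial-time algorithm for mean-payoff games, already from the case of diagonal matrices.
}\end{example}

Because float data are allowed, optimization reduces to feasibility.

\begin{corollary}[{\bf Optimization}]
Let $c$ be a vector of floats, and suppose that $\sum_kc_kx_k$ attains its minimum $v$ over the solutions of {\rm(\ref{LMI})}, where $x=y/y_0$. In time polynomial in $L$ and $\log(1/\eps)$ one can find $y$ as in Theorem {\rm\ref{sdp}(b)} with
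$$\sum_kc_kx_k\le v+\eps\Big(|v|+\sum_k|c_kx_k|\Big).$$
\end{corollary}
\begin{proof}
Append the $1\times1$ block $\tau y_0-\sum_{k\ge1}c_ky_k$. Use Theorem \ref{sdp}, with accuracy $\eps':=2^{1-p}\le\eps/3$, as the test in (\ref{bisect}). The output satisfies $\sum c_kx_k\le\tau+\eps'|\tau|+\eps'\sum|c_kx_k|$. Since $\tau\le v+\eps'|v|$, we have $\tau+\eps'|\tau|\le v+3\eps'|v|$.
\end{proof}

Because the equations $y\in V$ are not perturbed, we can also obtain exact solutions.

\begin{corollary}[{\bf Exact Solutions of Arbitrary Magnitude}]\label{exact}
Let $\mathcal A$ be a rational affine space of symmetric $n\times n$ matrices and let $\kappa\ge2$ be an integer. In time polynomial in $L$ and $\log\kappa$, one can either report correctly that no $X\in\mathcal A$ satisfies $\kappa X\succeq\Diag X$, or find $X\in\mathcal A$ with
$$2\kappa X\succeq\Diag X\succeq0.$$
The entries of $X$ are float sums divided by a common positive float sum.
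\end{corollary}
\begin{proof}
Let $V$ be the linear span of $\{1\}\times\mathcal A$. Its coordinates are $y_0$ and the entries of $X$ on and above the diagonal. Apply Theorem \ref{sdp} to the pencil $X':=X-\kappa^{-1}\Diag X$ with $\eps:=1/(6n\kappa)$. Each entry of this pencil involves a single variable. So in case (b) we have $X'+E\succeq0$ with $|E|\le\eps|X'|$.

The principal minors of orders one and two give $X'_{ii}\ge0$ and $(1-\eps)|X'_{ij}|\le(1+\eps)\sqrt{X'_{ii}X'_{jj}}$. Hence $X_{ii}\ge0$ and $|E_{ij}|\le3\eps\sqrt{X_{ii}X_{jj}}$. Therefore $E\preceq3n\eps\Diag X$, and
$$X\succeq\kappa^{-1}\Diag X-E\succeq(2\kappa)^{-1}\Diag X.$$
We return $X/y_0\in\mathcal A$.
\end{proof}

\begin{remark}[{\bf Comparison with the classical guarantee}]{\rm
If $\mathcal A$ contains a matrix with $rI\preceq X\preceq RI$, the ellipsoid method needs time polynomial in $L$, $\log R$ and $\log(1/r)$. Such a matrix satisfies $\kappa X\succeq\Diag X$ for $\kappa\ge R/r$, so Corollary \ref{exact} covers this case. Its hypothesis is, in addition, invariant under $X\mapsto DXD$ for positive diagonal $D$, and it allows an unknown set of zero rows. If $\kappa$ is not known, one tries $\kappa=2^{2^i}$ for $i=0,1,\ldots$ in turn.
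}\end{remark}

We now return to the Lasserre hierarchy. Let $f,g_1,\ldots,g_m$ be rational polynomials in $n$ variables, not necessarily convex, and let $\mu$ be rational. A {\em certificate of order $k$} is an identity
\begin{equation}\label{cert}
f-\mu=\sigma_0-\sum_{j=1}^m\sigma_jg_j,
\end{equation}
in which every summand has degree at most $2k$ and each $\sigma_j$ is given by a Gram matrix $Q_j\succeq0$ in the monomial basis. The extended hierarchy of \cite{JPL} is the case in which $f-c$ is one of the $g_j$, for a constant $c>f^*$. We call the certificate {\em $\kappa$-conditioned} if $\kappa Q_j\succeq\Diag Q_j$ for all $j$.

\begin{corollary}[{\bf Finding Sum-of-Squares Certificates}]\label{sos}
If a $\kappa$-conditioned certificate of order $k$ exists, then an exact certificate of order $k$, for the same $f$ and $\mu$, can be found in time polynomial in $L$, $\binom{n+k}{k}$ and $\log\kappa$. No Archimedean condition and no bound on its coefficients are required.
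\end{corollary}
\begin{proof}
Identity (\ref{cert}) defines a rational affine space of block-diagonal matrices $Q_0\oplus\cdots\oplus Q_m$. Apply Corollary \ref{exact}.
\end{proof}

\begin{example}[{\bf Huge but well-conditioned certificates}]{\rm
The following convex program is a variant of the examples in \cite{OD,RW}. Let
$$f=-x_1,\qquad g_i=x_i^2-x_{i+1}\quad(i<n),\qquad g_n=x_n^2,$$
so that $f^*=0$, and take $\mu=-1/4$. Evaluating (\ref{cert}) at $x_i=2^{-2^{i-1}}$ gives $\sigma_n(x)\ge2^{2^n-2}$. Thus in every certificate, of any order, the absolute values of the coefficients have a doubly exponential sum.

On the other hand, put $c_0=1$ and $c_i=4nc_{i-1}^2$. Then (\ref{cert}) holds with $\sigma_i=c_i$ for $i\ge1$ and
$$\sigma_0=\tfrac14+\sum_{i=1}^n(c_ix_i^2-c_{i-1}x_i).$$
Scaled to have unit diagonal, the Gram matrix of $\sigma_0$ has off-diagonal entries $-1/(2\sqrt n)$ in its first row and column, and no others. Its least eigenvalue is $1/2$. So this certificate is $2$-conditioned, and Corollary \ref{sos} finds an exact certificate in polynomial time.
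}\end{example}

Our last result shows that the algorithm of Theorem \ref{sdp} almost always answers the exact question correctly. The perturbation model is of the zero-preserving relative kind proposed by Spielman and Teng \cite{ST}.

\begin{theorem}[{\bf Exact Feasibility for Almost All Trailing Bits}]\label{generic}
Let $A_0,\ldots,A_m$ be symmetric $n\times n$ matrices with $M$ nonzero entries in all on and above their diagonals. Suppose that these entries are $\pm\mu_l2^{e_l}$, with binary integers $e_l$ and integers $2^{p-1}\le\mu_l<2^p$. Replace the last $s<p$ bits of every $\mu_l$ by independent uniform bits.

There is a deterministic polynomial-time algorithm that decides correctly whether $A_0+\sum_kx_kA_k\succeq0$ has a solution, except with probability at most
$$4M\cdot3^{2M+m+n^2+1}\cdot2^{-s}$$
over the choice of these bits. It never declares a feasible instance infeasible.
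\end{theorem}
\begin{proof}
Run the algorithm of Theorem \ref{sdp} with $V=\R^{m+1}$ and $\eps=2^{-p}$, and answer ``feasible'' in case (b). Let $S\subseteq\R^M$ be the set of real vectors $\mu$ for which the instance is feasible, and put
$$S_l:=S+\big([-1,1]^l\times\{0\}^{M-l}\big).$$
A wrong answer requires $\mu\in S_M\setminus S_0$, and hence $\mu\in S_l\setminus S_{l-1}$ for some $l$.

Fix $l$ and all coordinates of $\mu$ except $\mu_l$. Write $A^\mu(x)$ for the affine pencil with data $\mu$. The set of values $\mu_l$ with $\mu\in S_{l-1}$ is the projection of the real algebraic set
$$A^{\mu+u}(x)=BB^T,\qquad u_i^2+v_i^2=1\ \ (i<l),\qquad u_i=v_i=0\ \ (i\ge l),$$
in the variables $\mu_l,u,v,x,B$. These equations have degree at most two in $\nu=2M+m+n^2+1$ variables. By Milnor's bound \cite{Mil}, the projection is a union of at most $3^\nu$ intervals.

If $\mu\in S_l\setminus S_{l-1}$, then $\mu_l$ lies outside these intervals but within distance one of one of them. At most $4\cdot3^\nu$ integers have this property, while $\mu_l$ is uniform on $2^s$ integers. Summing over $l$ gives the bound.
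\end{proof}

\begin{remark}[{\bf Scope}]{\rm
The error in (\ref{backward}) is relative, and it can be large in absolute terms. Likewise, Corollary \ref{exact} gives no polynomial bound when every solution is singular after its zero rows are deleted, or is doubly exponentially close to singular after diagonal scaling. Lemma \ref{solver}, which comes from recent preprints, is the only non-classical ingredient of this section, and it is used only to compute the vector $q$.
}\end{remark}

\section{Appendix: Proofs of the Lemmas on Floats, Growth and Approximate Evaluation}

\noindent{\bf Proof of Lemma \ref{floats}}.
{\bf (Signs)} After clearing denominators, the sum is $\sum_ic_i2^{e_i}$ with integers $c_i$ and $\sum_i|c_i|<2^B$. Sort the exponents and cut the list at every gap larger than $B+p$. Within a group the exponents have polynomial spread, so the group can be added exactly. If all groups vanish, the sum is zero. Otherwise, let $e$ be the least exponent in the highest nonzero group. That group has absolute value at least $2^e$, and the lower groups together have absolute value less than $2^{e-p}$. So it gives the sign and, after increasing $p$ by one, the required approximation.

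Taking $p=0$ shows also that the sign does not change if every gap larger than $B$ is shortened to $B+1$.
\medskip

\noindent{\bf (Linear programs)} Dual feasibility of a basis does not depend on the right-hand sides. By Cramer's rule, primal feasibility of a basis is determined by the signs of integer combinations of the $2^{e_i}$. The absolute values of the coefficients in each combination sum to less than $2^B$, for a computable $B$ that is polynomial in the length of the forms $c_i$.

Shorten every gap larger than $B$ between the sorted $e_i$ to $B+1$, and shift the exponents so that the least is zero. The new linear program has rational data of polynomial length and the same optimal bases. Compute a primal and dual feasible basis for it \cite{GLS}, and evaluate this basis at the original right-hand sides.
\medskip

\noindent{\bf (Adapted coordinates)} Go through the $a_i$ in order of increasing $w_i$, and keep each form that is independent on $V$ of those already kept. Let $a_{i_1},\ldots,a_{i_r}$ be the forms kept, let $b_1,\ldots,b_r$ be the dual basis of $V$, and put $\omega_l:=w_{i_l}$. Then $a_{i_l}(\Phi\xi)/w_{i_l}=\xi_l$, which gives the lower bound.

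By the greedy choice, $a_i(b_l)\ne0$ implies $\omega_l\le w_i$. So the upper bound holds with any integer $\Gamma\ge\max_i\sum_l|a_i(b_l)|$. \qed
\bigskip

\noindent{\bf Proof of Lemma \ref{growth}}.
The polynomial $t\mapsto D(tx)$ takes values in $[0,D(x)]$ on $[0,1]$. By interpolation, its coefficients are bounded in absolute value by $D(x)$ times a constant depending only on $d$. Its constant and linear coefficients vanish, because $0$ is a minimizer with value $0$. This proves (\ref{shrink}). It also shows, for a suitable $C_d$, that every homogeneous part of $D$ is at most $C_dD$. By convexity and (\ref{shrink}),
\begin{equation}\label{triangle}
D(x+y)\le\tfrac12\big(D(2x)+D(2y)\big)\le2C_d\big(D(x)+D(y)\big).
\end{equation}

We prove (\ref{sandwich}) by induction on the degree. If $D=0$, no forms are needed. Otherwise $D$ has even degree $k\ge2$, and its leading form $H(x)=\lim_{t\to\infty}t^{-k}D(tx)$ is convex and non-negative. Let
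$$V':=\{v\mid\partial_vH\equiv0\}.$$
This is a rational subspace. Compute a rational projection $\pi$ with kernel $V'$, and let $U$ be its image.

We claim that $H(u)\ge\|u\|^k/\Gamma_3$ for $u\in U$. Let $\|u\|=1$. The map $u\mapsto\partial_uH$ is rational and injective on $U$, so by Cramer's rule some coefficient of $\partial_uH$ has absolute value at least $2^{-\poly(L)}$. By interpolation, and since $\partial_uH$ is odd, there is $z\in[-1,1]^n$ with $\partial_uH(z)\ge1/\Gamma_4$. For $t>0$, convexity gives
$$t/\Gamma_4\le H(z+tu)\le2^{k-1}\big(H(z)+t^kH(u)\big).$$
Choosing $t=\Gamma_4(1+2^{k-1}H(z))\le2^{\poly(L)}$ yields $H(u)\ge2^{1-k}t^{-k}$, and the claim follows.

Write $x=u+v$ with $u=\pi x$. Then
$$\|u\|^k\le\Gamma_3H(u)=\Gamma_3H(x)\le\Gamma_3C_dD(x),\qquad D(\pm u)\le\Gamma_5(1+\|u\|^k).$$
Apply (\ref{triangle}) to $x=u+v$ and to $v=x+(-u)$. It follows that $1+D(x)$ and
$$1+\|\pi x\|^k+D(x-\pi x)$$
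are within a factor $2^{\poly(L)}$ of each other.

The polynomial $x\mapsto D(x-\pi x)$ satisfies the hypotheses of the lemma. Its degree is less than $k$, because $H$ vanishes on $V'$. Take the coordinates of $\pi x$, with exponent $k$, together with the forms given by the induction hypothesis. There are at most $d$ steps, so all bit lengths remain polynomial. \qed
\bigskip

\noindent{\bf Proof of Lemma \ref{inexact}}.
Put $\lambda:=1-\gamma$. We run the algorithm of Lemma \ref{solver}, and may assume that its last query is its output. We answer the queries $q^t$ by vectors $b^t\in[0,1]^N$ such that
$$\|b^t-G(q^t)\|\le\eta,\qquad\|b^t-b^s\|\le\lambda\|q^t-q^s\|\quad(s<t).$$
Suppose that this has been done for the earlier queries. For each coordinate $k$, let $I_s$ be the interval with centre $b_k^s$ and radius $\lambda\|q^t-q^s\|$, and let
$$J:=[G_k(q^t)-\eta,\,G_k(q^t)+\eta]\cap[0,1].$$
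Any two of the $I_s$ meet, by the triangle inequality. Each $I_s$ meets $J$, since both contain the point of $[0,1]$ nearest to $b_k^s+G_k(q^t)-G_k(q^s)$. Hence $I:=\bigcap_{s<t}I_s$ meets $J$.

The approximate oracle, truncated to $[0,1]$, supplies a point of $J$. Let $b_k^t$ be the point of $I$ nearest to it. Then $b_k^t\in I\cap J$, as required. Each answer is an oracle value plus at most $t$ terms of the form $\pm\lambda\|q^{s}-q^{s'}\|$, so it has polynomial length.

At every stage, the answers given so far are the values of the $\lambda$-contraction of $[0,1]^N$ with coordinates
$$q\mapsto\min\Big\{1,\ \min_s\big(b_k^s+\lambda\|q-q^s\|\big)\Big\}.$$
So the algorithm stops within its time bound, at a query $q^t$ with $\|b^t-q^t\|\le\eta$. Then $\|G(q^t)-q^t\|\le2\eta$, and $q^t$ is within $2\eta/\gamma$ of the fixed point of $G$. \qed

\end{document}
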